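\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bZ}{\mathbb{Z}}\newcommand{\bN}{\mathbb{N}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cG}{\mathcal{G}}\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cM}{\mathcal{M}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}\newcommand{\bU}{\mathbf{U}}
\newcommand{\fv}{\mathfrak{v}}\newcommand{\fq}{\mathfrak{q}}
\newcommand{\oq}{_\bQ}\newcommand{\lra}{\longrightarrow}
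\newcommand{\Diff}{\mathrm{Diff}}\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Emb}{\mathrm{Emb}}\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Bun}{\mathrm{Bun}}\newcommand{\hAut}{\mathrm{hAut}}
\newcommand{\Aut}{\mathrm{Aut}}\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GC}{\mathrm{GC}}\newcommand{\GW}{\mathrm{GW}}
\newcommand{\STop}{\mathrm{STop}}
\DeclareMathOperator{\fib}{fib}

\title{On diffeomorphisms of even-dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the higher rational homotopy groups of the diffeomorphism group of any compact oriented manifold $M$ of dimension $2n\geq 6$, with no restriction on the degree or the fundamental group. Apart from homotopy automorphisms and hermitian $K$-theory, they are obtained by spectral sequences from Kontsevich's graph homology, with coefficients in the homology of the spaces of maps from graphs to $M$. We deduce a formula for $\pi_k(B\Homeo(M))\otimes\bQ$ in degrees $3\leq k\leq 4n-7$ for closed aspherical manifolds satisfying the Farrell--Jones conjectures. For closed hyperbolic manifolds we show that these groups vanish outside explicit bands.
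\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
Surgery and pseudoisotopy theory describe the automorphisms of a compact manifold in terms of homotopy theory and hermitian $K$-theory \cite{WW}. The description applies to every high-dimensional manifold, but only in the pseudoisotopy stable range, for which Igusa's estimate is about a third of the dimension \cite{Igusa}. Its best known consequence goes back to Farrell and Hsiang \cite{FH78}: if $M$ is closed and aspherical and satisfies the Farrell--Jones conjectures, then $\pi_k(B\Homeo(M))\otimes \bQ=0$ for $k\geq3$ in that range (see \cite{Luck}).

Beyond it, calculations have been made for particular manifolds. Kupers and Randal-Williams \cite{KRW} computed the rational homotopy groups of $B\Diff_\partial(D^{2n})$ up to degree $4n-10$, and showed that the classes not detected by Pontrjagin classes lie in bands. Odd-dimensional discs are treated in \cite{KrRW}, with consequences for simply-connected spin manifolds in \cite{GKK}. Solid tori are treated, up to about their dimension, in \cite{BRW,LFME}. Randal-Williams \cite{RW} has proposed that the bands for the disc are given by the homology of Kontsevich's graph complex \cite{Kon}. There is evidence that graphs matter for other manifolds too. Watanabe \cite{Wat} constructed non-trivial bundles from theta graphs decorated by the fundamental group, and Budney and Gabai \cite{BG} proved that $\pi_{d-3}(B\Homeo(M))$ is infinitely generated for closed hyperbolic $d$-manifolds. We show that in even dimensions graphs account, rationally, for everything the classical theory misses.

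\subsection{Statement of results}
Throughout, $M$ is a compact connected oriented smooth manifold of dimension $2n\geq6$, closed or not, with fundamental group $\pi$. Homology has rational coefficients unless indicated, and $\pi_k(-)\oq=\pi_k(-)\otimes\bQ$. Let $\hAut_\partial(TM)$ be the monoid of bundle maps $TM\to TM$ which cover a homotopy equivalence and are the identity over $\partial M$. It is a homotopy-theoretic object, so the problem is to understand the tangential structure space
\[\cS(M)\coloneqq\fib\big(B\Diff_\partial(M)\to B\hAut_\partial(TM)\big)_0.\]

There are two ingredients. The first is the rational hermitian $K$-theory $\GW_k(M)$ of the group ring of $\Omega M$, in the spirit of \cite{BF}. We define it by a plus-construction in Section \ref{sec:torelli}. If $M$ is aspherical it is the rationalised hermitian $K$-theory of $(-1)^n$-quadratic forms over $\bZ\pi$.

The second is the graph complex
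\[\GC(M)\coloneqq\bigoplus_{\Gamma}\big[H_*(\Map(\Gamma,M))\otimes\det(\mathrm{Edges}(\Gamma))\big]^{\Aut(\Gamma)}.\]
The sum is over isomorphism classes of finite connected graphs with all vertices of valence $\geq3$, with loops and multiple edges allowed. If $\Gamma$ has $e$ edges and $v$ vertices then $H_j$ is placed in degree $2n(e-v)-e+j$. The differential is $(dx)_\Gamma=\sum_a a\wedge x_{\Gamma/a}$, where $a$ runs over the edges which are not loops and we use the equivalence $\Map(\Gamma/a,M)\simeq\Map(\Gamma,M)$. For contractible $M$ this is Kontsevich's even graph complex.

\begin{atheorem}\label{thm:A}
There is a map $F(M)\to\cS(M)$ with the following properties.
\begin{enumerate}[(i)]
\item In degrees $k\geq2$ there is a long exact sequence
\[\cdots\to\GW_{k+2}(M)\to\pi_k(F(M))\oq\to\pi_k(\cS(M))\oq\to\GW_{k+1}(M)\to\cdots.\]
\item There are a graded vector space $\mathbf{E}_*(M)$ and strongly convergent spectral sequences
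\[H_*(\GC(M))\Longrightarrow \mathbf{E}_*(M)\Longrightarrow\pi_*(F(M))\oq\qquad(*\geq2).\]
The differentials of the first raise the number of edges by one and raise the first Betti number of the graph. Those of the second raise the number of edges by at least two.
\end{enumerate}
\end{atheorem}

Graphs of first Betti number $m+1$ contribute in degrees $\geq(2n-3)m$. The lowest contribution comes from the theta graph $\Theta$, which has two vertices joined by three edges. Its automorphism group is $\mathfrak S_3\times C_2$, and we set
\[\Theta_k(M)\coloneqq\big[H_{k-2n+3}(\Map(\Theta,M))\otimes\mathrm{sign}_{\mathfrak S_3}\big]^{\mathfrak S_3\times C_2}.\]

\begin{acorollary}\label{cor:B}
For $2\leq k\leq4n-7$ we have $\pi_k(F(M))\oq\cong\Theta_k(M)$.
\end{acorollary}

For homeomorphisms of aspherical manifolds, hermitian $K$-theory cancels and only graphs remain. Say that $\pi$ satisfies the \emph{rational Farrell--Jones conjectures} if the assembly maps for the $K$- and $L$-theory of $\bZ\pi$ are rational isomorphisms. This holds for instance when $M$ is closed and non-positively curved \cite{Luck}.

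\begin{atheorem}\label{thm:C}
Let $M$ be closed and aspherical, and let $\pi$ satisfy the rational Farrell--Jones conjectures. Then
\[\pi_k(B\Homeo(M))\oq\cong\Theta_k(M)\qquad\text{for }3\leq k\leq4n-7.\]
\end{atheorem}

The components of $\Map(\Theta,M)$ are the classifying spaces of the centralisers of the homomorphisms $\pi_1(\Theta)\to\pi$, so this formula is explicit. It gives zero for $k<2n-3$. For the torus it is infinite-dimensional in all remaining degrees of the range. For a hyperbolic manifold it is infinite-dimensional for $k=2n-3$ and $k=2n-2$, and zero in the rest of the range. In that case we can go further.

\begin{atheorem}\label{thm:D}
If $M$ is closed and hyperbolic, then the groups $\pi_k(B\Homeo(M))\oq$ with $k\geq3$ vanish unless $k\in\bigcup_{m\geq1}[(2n-3)m,(2n-1)m]$.
\end{atheorem}

\begin{remark}
We do not determine the differentials or the connecting map of Theorem \ref{thm:A} in general, and we prove nothing in odd dimensions.
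\end{remark}

\subsection{Outline of the proof}
The argument of \cite{KRW} compares diffeomorphisms of a stabilised disc with self-embeddings, and applies embedding calculus to the latter. This needs handle codimension at least three, so it is unavailable for closed manifolds. We apply embedding calculus only to the copies of $S^n\times S^n$ which are added.

\subsubsection*{Step 1: descent}
For a set $S$ of added copies we form a Torelli space $X_1(S)$, following the construction of $X_1(g)$ in \cite{KRW}, and put $F(M)=X_1(\varnothing)$. Multiple disjunction shows that the homotopy groups of $F(M)$ are those of a limit of spaces $X_1(S)$ with $S$ infinite (Section \ref{sec:stab}).

\subsubsection*{Step 2: stable homology}
These spaces are rationally simply-connected, and the theorem of Galatius and Randal-Williams computes the homology of certain of their homotopy quotients (Sections \ref{sec:nil} and \ref{sec:stable}).

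\subsubsection*{Step 3: splitting the intersection form}
We do not compute the homology of $X_1(S)$. We pass to spaces $\cX(I)$ over which the added intersection form is split into summands indexed by $I$, instead of being trivialised. Their homology is described by graphs with edges coloured by $I$ (Section \ref{sec:split}). This builds on the twisted Miller--Morita--Mumford classes and contraction formulas of \cite{KRW20}, which were related to graph complexes in \cite{KRW23}.

\subsubsection*{Step 4: taking the limit}
Passing to the $\cX(I)$ does not change the limit, and in the limit the colours disappear and leave $\GC(M)$ (Section \ref{sec:proofA}). The applications are in Section \ref{sec:asph}.

\subsubsection*{Conventions}
Fibres, pullbacks and limits are homotopy ones. Chain complexes are objects of the derived $\infty$-category, $V[n]$ is $V$ shifted up by $n$, and $\Sym$ uses the Koszul sign rule.

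\section{Background on graph complexes}\label{sec:graphs}

\subsection{Polynomial functors}
Let $Y$ be a functor from the poset of finite subsets of a countably infinite set to chain complexes. Call $Y$ \emph{polynomial} if there is an $r$ such that its restriction to the cube of subsets of $I$ is cartesian whenever $|I|>r$. In that case
\begin{equation}\label{eq:desc}
Y(\varnothing)\overset{\sim}\lra\lim_{I\neq\varnothing}Y(I).
\end{equation}
Equivalently, $Y$ has a finite filtration whose quotients are sums of functors that are constant on $\{I\supset I_0\}$ and zero elsewhere, with $|I_0|$ bounded. So polynomial functors are closed under extensions, retracts and tensor products.

\subsection{Coloured graphs}
A \emph{pointed graph} is a finite, possibly disconnected, graph with a distinguished vertex $*$ of any valence. The other vertices are called \emph{internal} and must have valence $\geq3$. If there are $e$ edges and $v$ internal vertices, the \emph{weight} is
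\[w=2(e-v)=\mathrm{val}(*)+\sum_{u\text{ internal}}(\mathrm{val}(u)-2).\]
There are finitely many pointed graphs of each weight. Let $M^\Gamma$ be the space of based maps $\Gamma\to M$.

For a finite set $I$, a \emph{colouring} $c$ is a function from the edges to $I\sqcup\{\mathrm{odd}\}$. Let $C(I)$ consist of the families
\[x_{\Gamma,c}\in H_*(M^\Gamma)\otimes\det(\text{odd edges})\]
which are invariant under isomorphisms and vanish on almost all isomorphism classes. A class in $H_j(M^\Gamma)$ has \emph{internal degree} $t=nw+j$, and its degree is $t$ minus the number of odd edges. Define
\begin{equation}\label{eq:d}
(dx)_{\Gamma,c}=\sum_{a\text{ odd}}a\wedge\Big(x_{\Gamma/a,c}-\sum_{i\in I}x_{\Gamma,c[a\mapsto i]}\Big),
\end{equation}
where $x_{\Gamma/a,c}=0$ if $a$ is a loop. The operations at distinct edges commute, so $d^2=0$. The differential preserves $w$ and $t$. The coproduct with components $x_{\Gamma\vee\Gamma'}\in H_*(M^\Gamma)\otimes H_*(M^{\Gamma'})$ makes $C(I)$ a cocommutative dg coalgebra, functorial for inclusions by extension by zero. Let $C^0(I)$ be the part without odd edges, and $K(I)\subset C^0(I)$ the subcoalgebra of cycles.

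\begin{lemma}\label{lem:koszul}\
\begin{enumerate}[(i)]
\item If $i\in I$ then $K(I)\to C(I)$ is a quasi-isomorphism, and the restriction $K(I)\to C^0(I\setminus i)$ is an isomorphism.
\item There is a quasi-isomorphism of coalgebras $\Sym(\GC(M))\to C(\varnothing)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), filter by the number of internal vertices, which is bounded in each weight. On the associated graded, $\Gamma$ contributes the $\Aut(\Gamma)$-invariants of $H_*(M^\Gamma)\otimes[\bQ^I\to\bQ]^{\otimes e}$, where the map is the sum. This map is onto, and its kernel projects isomorphically to $\bQ^{I\setminus i}$.

For (ii), the graphs in which $*$ is isolated span the subcoalgebra $\Sym(\GC(M))$. Consider the quotient complex. If $*$ is univalent, call its edge the stem, and filter by the number of edges which are not a stem. Only the term of \eqref{eq:d} given by the stem survives on the associated graded. Collapsing the stem is an equivalence from the groupoid of graphs with $\mathrm{val}(*)=1$ to that of graphs with $\mathrm{val}(*)\geq2$, so the quotient is acyclic.
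\end{proof}

For a coaugmented cocommutative dg coalgebra $C$, let $\cL C=\mathrm{Lie}(\overline C[-1])[1]$ with Quillen's differential \cite{Quillen}. Then $\cL\Sym(V)\simeq V$.

\begin{corollary}\label{cor:limK}
In each internal degree, $\lim_{I\neq\varnothing}\cL K(I)\simeq\GC(M)$.
\end{corollary}

\begin{proof}
In a fixed internal degree the bracket length is bounded, so $\cL$ preserves the quasi-isomorphisms of Lemma \ref{lem:koszul}. The number of edges is bounded too, so $I\mapsto\cL C(I)$ is polynomial. Now apply \eqref{eq:desc}.
\end{proof}

\section{Stabilisation and Torelli spaces}\label{sec:stab}

\subsection{Moduli spaces}
Fix a disc $D\subset\mathrm{int}(M)$ centred at the basepoint $*$, and disjoint half-balls in $D\setminus *$ along $\partial D$, indexed by $s\in\bN$. Let $W_s\cong W_{1,1}$ be the connected sum of the $s$th half-ball with $S^n\times S^n$. For finite $S\subset\bN$, let $M_S$ be the result of making these connected sums for $s\in S$, and put
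\[N_S=(M\setminus\mathrm{int}(D))\cup\textstyle\bigcup_{s\in S}W_s.\]
This is the complement of a disc around $*$ in $M_S$. We write $W_S\cong W_{|S|,1}$ for the boundary connected sum of the $W_s$ in $N_S$.

Let $\theta\colon M\to B\mathrm O(2n)$ classify $TM$, so that a $\theta$-structure is a bundle map to $TM$. Give $N_S$ the $\theta$-structure which is the identity outside $D$, and on each $W_s$ maps to $D$ by a standard framing in the sense of \cite[Section 2.2]{GRW}. Let $\cM(S)$ be its path component in the homotopy quotient of $\Bun_\partial(TN_S,TM)$ by $\Diff_\partial(N_S)$. This is functorial for inclusions. Here and below, functors are extended to infinite $S\subset\bN$ by taking colimits.

A family in $\cM(S)$ over a base $B$ can be closed up by the missing disc. The result is an $M_S$-bundle $E\to B$ with a section $s$, and a map $f\colon E\to M$ of fibrewise degree one with $f\circ s=*$. For $S=\varnothing$ the map $f$ is an equivalence on each fibre, so the choice of a disc with standard $\theta$-structure is contractible. Hence $\cM(\varnothing)\simeq\cS(M)$.

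We will use the following two theorems.

\begin{theorem}[Galatius--Randal-Williams {\cite[Theorem 1.5]{GRW}}]\label{thm:GRW}
Let $\theta'\colon B'\to B\mathrm O(2n)$ have connected domain. Let $N$ be a compact connected $\theta'$-manifold with non-empty boundary whose structure map $N\to B'$ is $n$-connected. After stabilising by infinitely many standard copies of $W_{1,1}$, the Pontrjagin--Thom map from the component of $N$ in the moduli space of $\theta'$-manifolds to $\Omega_0^\infty\mathbf{MT}\theta'$ is acyclic.
\end{theorem}

\begin{theorem}[Goodwillie--Klein {\cite[Theorem B]{GK}}]\label{thm:GK}
Let $N$ have dimension $2n\geq6$. Let $Q_1,\ldots,Q_m$, $m\geq2$, have handle dimension $\leq n$ relative to disjoint submanifolds $\partial_0Q_j\subset\partial N$. Then the cube $J\mapsto\Emb_{\partial_0}(\bigsqcup_{j\in J}Q_j,N)$ is $(3-2n+m(n-2))$-cartesian.
\end{theorem}

\subsection{The surgery kernel}
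A \emph{local system} on $M$ is a functor from the $\infty$-groupoid $M$ to chain complexes, over $\bQ$ unless indicated. We write $L_*$ for the value of $L$ at $*$. Let $R$ be the local system on $M\times M$ of chains on path spaces. A local system is \emph{free} if it is a finite sum of copies of $R(*,-)$.

For $f\colon M_S\to M$ as above, let $f_\sharp\bQ$ be the local system of chains on the homotopy fibres of $f$. Poincar\'e duality splits it as $\bQ\oplus P[n]$, where $P=P_S$ is free of rank $2|S|$. The class $\Delta_{M_S}\in H^{2n}(M_S\times M_S;(f\times f)^*R)$ dual to the diagonal is adjoint to the intersection pairing $f_\sharp\bQ\boxtimes f_\sharp\bQ\to R[2n]$. The splitting is orthogonal for this pairing, which restricts to $\Delta_M$ on $\bQ$ and to a hyperbolic form $\lambda$ on $P[n]$. Write $(1,\epsilon)$ for the components of the unit $\bQ\to f^*f_\sharp\bQ$.

All of this is natural in families. For a bundle $E\to B$ we obtain a class $\epsilon\in H^n(E,\partial E;f^*P)$, where $\partial E=B\times\partial M$ and $P$ now varies over $B$. On $E\times_BE$ we have
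\begin{equation}\label{eq:diag}
\lambda(\epsilon\times\epsilon)=\Delta_E-(f\times f)^*\Delta_M.
\end{equation}
The Umkehr map of $f$, followed by Poincar\'e duality in $M$, gives classes
\[\kappa_r=f_!(\epsilon^r)\in H^0\big(B;C_*(M;\Sym^r(P[n]))[-2n]\big).\]
Here $\kappa_1=0$, and $\kappa_2$ is the copairing $\omega$ dual to $\lambda$.

The automorphism group of $(P_S,\lambda)$ has as its group of components the unitary group of the hyperbolic form over $\bQ\pi$. For $k\geq1$ its $k$th homotopy group consists of the skew-adjoint matrices with entries in $H_k(\Omega M)$. Since $f$ is a normal map, $H_0(P_*)$ also contains the integral surgery kernel $P^\bZ_S$, a free $\bZ\pi$-module with a hyperbolic quadratic form \cite[Chapter 5]{Wall}. Let $U(S)$ be the automorphism group of this quadratic form, and $\bU(S)$ the pullback of $\Aut(P_S,\lambda)$ along $U(S)\to\pi_0\Aut(P_S,\lambda)$. We obtain maps $\cM(S)\to B\bU(S)$, natural in $S$.

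\subsection{Torelli spaces}\label{sec:torelli}
We omit $S$ from the notation when $S=\bN$. By Theorem \ref{thm:GRW} we have $\cM^+\simeq\Omega^\infty_0\mathbf{MT}\theta$. Its rational homotopy groups are $H_{2n+k}(M)=0$ for $k>0$. The commutator subgroup of $U$ is the perfect group $EU$ generated by elementary matrices, and $B\bU^+$ is an infinite loop space by the group-completion theorem. Set
\begin{gather*}
\GW_k(M)=\pi_k(B\bU^+)\oq,\qquad A_1(S)=\fib(\cM(S)\to\cM^+),\\
A_2(S)=\fib(B\bU(S)\to B\bU^+),\qquad X_1(S)=\fib(A_1(S)\to A_2(S)),
\end{gather*}
and $F(M)=X_1(\varnothing)$. The fibre sequence
\[F(M)\lra\cS(M)\lra\fib(\cM^+\to B\bU^+)\]
proves Theorem \ref{thm:A} (i).

Let $S$ be infinite. A bijection $\bN\cong S$ identifies $\cM\to B\bU$ with $\cM(S)\to B\bU(S)$. On each finite stage, its composite with the inclusion $S\subset\bN$ agrees with a permutation of summands, and so with an inner automorphism. Thus the inclusion is an equivalence on plus-constructions. In particular $A_1(S)$ and $A_2(S)$ are acyclic, and whatever we prove for $\bN$ holds for $S$.

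\subsection{Descent}
Partition $\bN$ into infinitely many infinite sets $\bN_j$, and write $\bN_J=\bigcup_{j\in J}\bN_j$.

\begin{proposition}\label{prop:descent}
Fix $k\geq2$. If $J_0$ is a large enough finite set then the map $F(M)\to\lim_{\varnothing\neq J\subset J_0}X_1(\bN_J)$ is an isomorphism on $\pi_k$.
\end{proposition}

\begin{proof}
Choose finite sets $S_j\subset\bN_j$. By isotopy extension, the fibre of $\cM(S_J)\to\cM(S_{J_0})$ is a union of components of
\begin{equation}\label{eq:emb}
\fib\big(\Emb_{\partial_0}(Q,N_{S_{J_0}})\to\Bun_{\partial_0}(TQ,TM)\big),\qquad Q=\textstyle\bigsqcup_{j\in J_0\setminus J}W_{S_j}.
\end{equation}
As $J$ varies, the spaces of bundle maps form a product cube, which is cartesian, and Theorem \ref{thm:GK} applies to the embedding spaces. So the connectivity of the total fibre of $J\mapsto\cM(S_J)$ tends to infinity with $|J_0|$, uniformly in the $S_j$. The same then holds for $J\mapsto\cM(\bN_J)$.

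The groups $\pi_iB\bU(\bN_J)$ with $i\geq2$ are quadratic functors of $\bQ^J$, so the cube $J\mapsto\Omega^2B\bU(\bN_J)$ is cartesian if $|J_0|\geq3$. The spaces $\cM^+$ and $B\bU^+$ give constant cubes. The claim follows.
\end{proof}

\section{Nilpotence}\label{sec:nil}

Let $G(S)=\pi_1\cM(S)$ and $\cI(S)=\ker(G(S)\to U(S))$, and let $G'$ be the commutator subgroup of $G$. It is perfect by Theorem \ref{thm:GRW}.

For large $g_0$, the commutator subgroup of the framed mapping class group of $W_{g_0,1}$ contains an element $\tau$ which acts on a hyperbolic basis by $e_2\mapsto e_2+e_1$ and $f_1\mapsto f_1-f_2$, and fixes the other basis vectors \cite[Section 4.4]{KRW}. Choose copies $\tau_1,\tau_2,\ldots\in G'$ of $\tau$ supported on disjoint sets of summands. They generate an abelian group $\Lambda$.

\begin{proposition}\label{prop:nil}\
\begin{enumerate}[(i)]
\item $\Lambda$ acts nilpotently on $\pi_k(\cM)\oq$ for each $k\geq2$.
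\item The group $\cI$ is solvable, and $\Lambda$ acts nilpotently on the quotients of its derived series.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to prove this for finite $S$ and the subgroup $\Lambda(S)$ generated by the $\tau_i$ supported in $S$, with bounds independent of $S$.

The group $G(S)$ acts trivially on $\pi_1(N_S)$ and on the first summand of $H_*(\widetilde M_S;\bZ)=H_*(\widetilde M;\bZ)\oplus P^\bZ_S$. On $P^\bZ_S$ we have $(\tau_i-1)(\tau_j-1)=0$ for all $i$ and $j$. So $\cI(S)\Lambda(S)$ acts nilpotently, with bounded class, on the integral homology of the universal cover of $N_S$. By induction over the Postnikov tower it acts nilpotently on $\pi_q(N_S)$, with class bounded in terms of $q$. The same holds for the action of $\Lambda(S)$ on the complement of $j$ points in $N_S$, with a bound depending also on $j$.

(i) The fibre of $\cM(\varnothing)\to\cM(S)$ is given by \eqref{eq:emb} with $Q=W_S$. The framed mapping class group of $W_S$ acts on the long exact sequence of this map, trivially on $\pi_*\cM(\varnothing)$ and by conjugation on the fibre. Consider the embedding calculus tower of the fibre \cite{Weiss,GW}. A given homotopy group depends on a number of stages which is independent of $S$.

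The first stage is the space of based maps from $W_S$ to $\fib(N_S\to M)$. The $j$th layer is a section space. As in \cite[Section 5.4]{KRW}, its rational homotopy groups are filtered by subquotients of the groups
\[H^p(W_S^j,\Delta_{\partial_0})\otimes\pi_q(\Phi_j),\qquad p\leq 2nj.\]
Here $\Delta_{\partial_0}$ consists of the tuples with two equal entries or an entry in $\partial_0W_S$, and $\Phi_j$ is the total fibre of the $j$-cube of configuration spaces of $N_S$. The coefficients are constant because $W_S$ is simply-connected. The first factor is built from boundedly many tensor powers of $H^*(W_S)$. The second embeds in $\pi_q$ of the complement of $j-1$ points in $N_S$, because adding points near the boundary splits the cube. So $\Lambda(S)$ acts nilpotently with bounded class on all of these groups, and likewise on the homotopy groups of the first stage.

(ii) Consider the homomorphisms $\cI(S)\to\pi_0\Diff_\partial(N_S)\to\pi_0\hAut_\partial(N_S)$. The kernel of the first is a quotient of $\pi_1\Bun_\partial(TN_S,TM)$. It is therefore filtered by subquotients of the groups $H^p(N_S,\partial;\pi_{p+1}\mathrm{Fr}(TM))$ with $1\leq p\leq2n$.

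By the surgery exact sequence, the kernel of the second is filtered by subquotients of three abelian groups: the group $[\Sigma(N_S/\partial),\mathrm{G}/\mathrm{O}]$, the Wall group $L^s_{2n+2}(\bZ\pi)$, and the group of isotopy classes of concordances of $N_S$ \cite{HW}. The action of $\Lambda(S)$ on the Wall group is trivial. So is its action on the last group, since by Hudson's theorem \cite{Hudson} every concordance is isotopic to one which is trivial on $W_S$. On the cohomology groups in these two lists the action is nilpotent with bounded class, since $\Lambda(S)$ is supported in $W_S$.

Finally, the image of $\cI(S)\Lambda(S)$ in $\pi_0\hAut_\partial(N_S)$ acts nilpotently on $\pi_q(N_S)$ for $q\leq2n$. The Postnikov induction of Dror and Zabrodsky \cite{DZ}, carried out relative to the boundary, shows that this image is a nilpotent group. Its class is bounded in terms of $n$ and the classes of those actions.
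\end{proof}

The space $X_1$ is the fibre of $\cM\to B\bU\times_{B\bU^+}\cM^+$, so $G$ acts on it in the based homotopy category.

\begin{corollary}\label{cor:nil}\
\begin{enumerate}[(i)]
\item The normal closure of $\tau_1$ in $G$ is $G'$, and it maps onto $EU$. The space $X_1$ is connected, and $\pi_1X_1$ is solvable.
\item Let $X^{(j)}\to X_1$ be the covering given by the $j$th derived subgroup of $\pi_1X_1$. Then $\Lambda$ acts nilpotently on each $H_q(X^{(j)})$.
\end{enumerate}
\end{corollary}

\begin{proof}
Connect one summand $W_s$ to the boundary along a loop $\gamma\in\pi$. Together with $g_0-1$ other summands this gives a standardly framed copy of $W_{g_0,1}$, and $\tau$ implanted there acts as an elementary matrix with entry $\gamma$. Such matrices and their integral conjugates generate $EU$, so the image of $G$ contains $EU$. The commutator relations between elementary matrices show that $\tau$ normally generates $EU$. So the quotient of $G'$ by the normal closure of $\tau_1$ is a subquotient of $\cI$. It is both perfect and solvable, hence trivial.

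The group $\pi_1A_2$ is the universal central extension of $EU$. Thus $\pi_1A_1$ maps onto it, and $X_1$ is connected. The group $\pi_1X_1$ is a central extension of a subgroup of $\cI$, so it is solvable.

For (ii), $\Lambda$ acts nilpotently on the higher homotopy groups of $B\bU$, and trivially on those of $\cM^+$ and $B\bU^+$. By Proposition \ref{prop:nil} it acts nilpotently on the rational homotopy groups of the universal cover of $X_1$, and hence on its homology groups. Also, $\pi_1X^{(j)}$ has a finite $\Lambda$-invariant subnormal series with trivial action on the quotients. The Serre spectral sequences of the corresponding tower of coverings give the claim.
\end{proof}

We will use that any lift of $\tau$ normally generates $\pi_1A_2$, as this group is a perfect central extension of $EU$.

\section{Stable homology}\label{sec:stable}

\subsection{Manifolds with a twisted cohomology class}
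Let $L$ be a local system of connective complexes of abelian groups on $M$, whose rationalisation is free or the suspension of a free system. Using the rationalisation, put
\[\fq(L)=C_*(M;\Sym^2(L[n]))[-2n],\qquad \fv(L)=L_*[n]\oplus\bigoplus_{r\geq3}C_*(M;\Sym^r(L[n]))[-2n].\]
Note that $\fv(L)$ is $n$-connective. Consider pairs of a point of $\cM$ and a point $\eta\in\Omega^\infty C^*(M_S,\partial M;f^*L[n])$, stabilised by pulling back $\eta$ along the collapse maps. Let $\cE_L$ be a path component of the space of such pairs on which $\eta$ induces a surjection $P^\bZ\to H_0(L_*)$. The classes $s^*\eta$ and $\kappa_r(\eta)=f_!(\eta^r)$ give maps from $\cE_L$ to $\Omega^\infty\fq(L)$ and $\Omega^\infty\fv(L)$.

\begin{proposition}\label{prop:GRW}
Each path component of a fibre of $\cE_L\to\cM^+\times\Omega^\infty\fq(L)$ maps to $\Omega^\infty\fv(L)$ by a rational homology equivalence.
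\end{proposition}

\begin{proof}
Let $B_L\to M$ be the fibrewise infinite loop space $\Omega^\infty(L[n])$, and $\theta_L$ its composite with $\theta$. The fibre of $s^*\eta\colon\cE_L\to\Omega^\infty(L_*[n])$ is a component of the stabilised moduli space of $\theta_L$-manifolds. Their structure maps are $n$-connected by the surjectivity assumption. So by Theorem \ref{thm:GRW} this fibre has an acyclic map to $\Omega^\infty_0\mathbf{MT}\theta_L$, over $\cM^+\simeq\Omega^\infty_0\mathbf{MT}\theta$. By the Thom isomorphism,
\[\mathbf{MT}\theta_L\otimes\bQ\simeq C_*(B_L)[-2n]\simeq\bigoplus_{r\geq0}C_*(M;\Sym^r(L[n]))[-2n].\]
The projection to the $r$th summand pulls back to $\kappa_r(\eta)$, up to translation and a non-zero scalar. The summands with $r=0,1$ have no homology in positive degrees. So each component of the fibre of $\Omega^\infty_0\mathbf{MT}\theta_L\to\cM^+\times\Omega^\infty\fq(L)$ is rationally the infinite loop space of the summands with $r\geq3$. We have shown that the map in question is a rational homology equivalence on fibres over the simply-connected space $\Omega^\infty(L_*[n])$ and its rationalisation. The claim follows.
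\end{proof}

For disjoint sets $S$ and $S'$, with $S$ finite and $S'$ infinite, put
\[A(S;S')=A_1(S\cup S')\times_{A_2(S\cup S')}A_2(S').\]
It is connected by Corollary \ref{cor:nil}. Over it the kernel has a constant orthogonal summand $P_S$.

\begin{corollary}\label{cor:AS}
The $P_S$-components of $s^*\epsilon$ and of the $\kappa_r$ with $r\geq3$ give a rational homology equivalence $A(S;S')\to\Omega^\infty\fv(P_S)$.
\end{corollary}

\begin{proof}
We may suppose $S\cup S'=\bN$. Let $L$ be obtained from $P_S$ by replacing $H_0$ with the lattice $P_S^\bZ$. The space of classes $\eta$ is a product of two factors. One is $\Omega^\infty C^*(M,\partial M;L[n])$, which is constant and has torsion homotopy groups, so does not affect the rational homology of a path component. The other is the space of maps $\varphi\colon P\to P_S$ which preserve the lattices, with $\eta=\varphi(\epsilon)$.

We have $\kappa_2(\eta)=(\varphi\otimes\varphi)(\omega)$. So a path from $\kappa_2(\eta)$ to the copairing of $P_S$ is the same as the structure of an isometric embedding on the adjoint of $\varphi$. On the other hand, the fibre of $B\bU(S')\to B\bU$ is the orbit of the inclusion in the space of isometric embeddings $P_S\to P$. Thus, if $\cE_L$ is the component of the orthogonal projection, a component of the fibre in Proposition \ref{prop:GRW} is $A(S;S')$, up to the torsion factor.
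\end{proof}

\subsection{The Torelli space is rationally simply-connected}

\begin{lemma}\label{lem:unip}
Let $V$ be a rational vector space, and $\tau\in\mathrm{GL}(V)$ an element with $\tau-1$ nilpotent. If $\tau$ normalises a locally finite subgroup of $\mathrm{GL}(V)$, then it centralises it.
\end{lemma}

\begin{proof}
Let $x$ lie in the subgroup. The function $m\mapsto\tau^mx\tau^{-m}$ is a polynomial with coefficients in $\mathrm{End}(V)$. Its values lie in the span of finitely many of them, which generate a finite group. So all the values lie in a finite-dimensional $\bQ$-algebra, and they generate a torsion subgroup of its units. Torsion subgroups of $\mathrm{GL}_N(\bQ)$ are finite. So the polynomial takes finitely many values, and is constant.
\end{proof}

\begin{proposition}\label{prop:simply}
We have $H_q(X_1)=0$ for $0<q<n$, and the universal covering of $X_1$ is a rational homology equivalence.
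\end{proposition}

\begin{proof}
Let $q>0$ be minimal with $V=H_q(X_1)\neq0$. By Corollary \ref{cor:nil} there is a largest $r\geq0$ such that $\rho=(\tau_1-1)\cdots(\tau_r-1)$ is non-zero on $V$. Let $S$ be the union of the supports of $\tau_1,\ldots,\tau_r$, and $S'$ its complement. The perfect group $\pi_1A_2(S')$ commutes with these elements in $EU$, hence also with their lifts in the central extension $\pi_1A_2$. So $\rho(V)$ is a non-zero quotient of $V$ as a $\pi_1A_2(S')$-module. The element $\tau_{r+1}$ acts trivially on it, so the whole group does. As $A_2(S')$ is acyclic, the Serre spectral sequence of $X_1\to A(S;S')\to A_2(S')$ gives
\[H_q(A(S;S'))=H_0(A_2(S');V)\neq0.\]
By Corollary \ref{cor:AS} we must have $q\geq n$.

For the second claim, let $J=\pi_1X_1$ and let $J^{(j)}$ be its derived series. Suppose inductively that $J/J^{(j)}$ is torsion and that $X^{(j)}\to X_1$ is a rational homology equivalence. Then $H_1(X^{(j)})=0$. So $J/J^{(j+1)}$ is a solvable torsion group, and hence locally finite. By Corollary \ref{cor:nil} and Lemma \ref{lem:unip}, its image in $\mathrm{GL}(H_q(X^{(j+1)}))$ is centralised by $\tau_1$, and so by $G'$. The image is therefore a quotient of $H_0(A_2;H_1(X_1;\bZ))$. This group vanishes because $A_1$ and $A_2$ are acyclic. So the locally finite deck group acts trivially on $H_*(X^{(j+1)})$, and $X^{(j+1)}\to X_1$ is a rational homology equivalence. As $J$ is solvable, the induction reaches the universal cover.
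\end{proof}

\subsection{Twisted homology of unitary groups}
For contractible $M$ the next result follows from Borel's theorem \cite{Borel} and invariant theory; for discrete rings compare \cite{Djament}. Our proof uses the weight argument of \cite[Theorem 3.15]{KRW20}.

\begin{proposition}\label{prop:borel}
For a finite set $T$, contraction with $\lambda$ gives an equivalence
\[C_*(A_2;P[n]^{\boxtimes T})\overset{\sim}\lra\bigoplus_{\text{perfect matchings of }T}R[2n]^{\boxtimes|T|/2}\]
of local systems on $M^T$.
\end{proposition}

\begin{proof}
It is enough to check this at the basepoint of $M^T$. Take $L=R(*,-)^{\oplus T}[1]$, with the action of $(\bQ^\times)^T$ by scaling. The fibre of $\cE_L\to\cM^+$ is the fibrewise infinite loop space over $A_1$ with fibre $\Omega^\infty(P_*[1])^T$, where we identify $P$ with its dual using $\lambda$. By Proposition \ref{prop:GRW}, its map $\kappa_2$ to the simply-connected space $\Omega^\infty\fq(L)$ is a homology isomorphism in degrees $<n$. On fibres this map sends a tuple $(v_t)$ to the matrix $(\lambda(v_t,v_{t'}))$.

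Pass to the eigenspace on which each factor $\bQ^\times$ acts with weight one. In the source it is $H_{*-|T|}(A_1;P_*^{\otimes T})$. In the target $\Sym(H_*\fq(L))$ it is the sum over matchings of $H_{*-|T|}(R(*,*)^{\otimes|T|/2})$, and the map between them is contraction. By Proposition \ref{prop:simply} we may replace $A_1$ by $A_2$. So contraction is an isomorphism on $H_j(A_2;P_*^{\otimes T})$ for $j<n-|T|$.

The triple $(A_2,P,\lambda)$ depends only on the homotopy type of $M$ and the parity of $n$. Replacing $M$ by $M\times D^{4i}$ for large $i$ gives the claim in all degrees.
\end{proof}

\section{The homology of split Torelli spaces}\label{sec:split}

Orthogonal sum maps the weak product of all the $A_2(\bN_i)$ to $B\bU$. This product is acyclic, so the map lifts uniquely to a based map to $A_2$. For disjoint finite sets $I$ and $J$ we may therefore define
\[\cX(I,J)=A_1(\bN_{I\cup J})\times_{A_2(\bN_{I\cup J})}\prod_{i\in I}A_2(\bN_i),\]
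functorially for inclusions. We have $\cX(\varnothing,J)=X_1(\bN_J)$. In this section we compute the homology of $\cX(I)\coloneqq\cX(I,\varnothing)$ for $I\neq\varnothing$.

\subsection{Classes associated to graphs}
Choose finite sets $S_i\subset\bN_i$ for $i\in I$, with cardinalities $g_i$ and union $S$. Put $B_S=\prod_iA_2(S_i)$ and $\cX_S=A_1(S)\times_{A_2(S)}B_S$, so that $\cX(I)$ is the colimit of the $\cX_S$. Over $B_S$ the kernel is an orthogonal sum $(P,\lambda)=\bigoplus_i(P_i,\lambda_i)$. The classes $s^*\epsilon$ and $\kappa_r$ with $r\geq3$ give a map from $\cX_S$ to the fibrewise infinite loop space $\Omega^\infty\fv(P)$ over $B_S$. On homology it is a map
\[\mu\colon H_*(\cX_S)\lra H_*(B_S;\Sym\,\fv(P)).\]
Give $P_*[n]$ weight $1$, and give the $r$th summand of $\fv(P)$ weight $r-2$.

Let $\Gamma$ be a pointed graph with edges coloured by $I$. Place the $r$th summand of $\fv(P)$ at each internal vertex of valence $r$, place $P_*[n]$ at each half-edge at $*$, and apply $\lambda_i$ along each edge of colour $i$. The result lies in a shift of $C_*(M^v;\bigotimes_{\text{edges}}R)\simeq C_*(M^\Gamma)$. Together these contractions give a weight-preserving map of coalgebras
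\[\gamma\colon H_*(B_S;\Sym\,\fv(P))\lra C^0(I).\]

These maps do not quite commute with stabilisation. When a summand $W_u$ is added, the old class $\epsilon$ extends over it with the constant value $s^*\epsilon$, and a new component $\epsilon_u$ supported in $W_u$ appears. Expanding $(\epsilon+\epsilon_u)^r$ shows that $s^*\epsilon$ is unchanged and that
\begin{equation}\label{eq:twist}
\kappa_r\longmapsto\kappa_r+\tbinom r2\,\omega_u\cdot(s^*\epsilon)^{r-2},
\end{equation}
where $\omega_u$ is the copairing of $W_u$, supported at $*\in M$. This formula defines weight-preserving stabilisation maps on $H_*(B_S;\Sym\,\fv(P))$ which are compatible with $\mu$. Let $V(I)$ be their colimit.

Stabilise a class from level $S$ to a larger level and apply $\gamma$. A tensor factor of $\omega_u$ pairs non-trivially only with a tensor factor of a copy of $\omega_u$. So the corrections in \eqref{eq:twist} contribute only along disjoint monochromatic cycles of $\Gamma$. Summing over $u$ gives, for each cycle of colour $i$, a factor equal to the number of new summands of colour $i$. Hence each component of the result is a polynomial in $(g_i)_{i\in I}$. Evaluating these polynomials at $g_i=0$ defines a map
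\[\tilde\gamma\colon V(I)\lra C^0(I).\]
Identities which hold at all large levels persist at zero, so $\tilde\gamma$ is a map of coalgebras. It commutes with the projections $V(I)\to V(I\setminus i)$ and $C^0(I)\to C^0(I\setminus i)$ which discard $P_i$. It is also natural for inclusions $I\subset I'$, as one sees by taking $S_i=\varnothing$ for $i\notin I$.

\begin{lemma}\label{lem:gamma}
The map $\tilde\gamma$ is an isomorphism. For $i\in I$, so is the composition
\[H_*(\cX(I))\xrightarrow{\tilde\gamma\mu}C^0(I)\lra C^0(I\setminus i).\]
\end{lemma}

\begin{proof}
Filter by the number of internal vertices, which is bounded in each weight. The corrections in \eqref{eq:twist} increase it. So on the associated graded, stabilisation is induced by the inclusions of the $P_i$, and $\tilde\gamma$ is contraction. Expand the tensor powers of $P=\bigoplus P_i$, and apply Proposition \ref{prop:borel} to each factor $A_2(\bN_i)$. The result is a sum over matchings of the half-edges with each pair coloured by $I$. Taking chains over $M^v$ and invariants under relabelling gives $C^0(I)$.

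The fibre of $\cX(I)\to\prod_{j\neq i}A_2(\bN_j)$ is a colimit of spaces $A(S;\bN_i)$. So by Corollary \ref{cor:AS}, applied fibrewise, the map $H_*(\cX(I))\to V(I\setminus i)$ is an isomorphism. This gives the second claim.
\end{proof}

\subsection{The relations}
By the lemma we may regard $H_*(\cX(I))$ as a subcoalgebra of $C^0(I)$. Filter it by the subspaces $F^w$ of classes whose components of weight $<w$ vanish. This filtration is finite in each degree.

\begin{proposition}\label{prop:split}
The associated graded of $H_*(\cX(I))$ is the subcoalgebra $K(I)\subset C^0(I)$.
\end{proposition}

\begin{proof}
Let $x\in F^w$. By Lemma \ref{lem:gamma}, at all large levels $S$ it is represented by a class, still called $x$, for which the components of $\mu(x)$ of weight $<w$ vanish. Let $\Gamma$ have weight $w$, let $a$ be an edge, and let $c$ colour the other edges by $I$. Consider
\[\sum_{i\in I}\gamma\mu(x)_{\Gamma,c[a\mapsto i]}.\]
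This is the value on $x$ of a fibre integral over the $v$-fold fibre product of $E$. In the integrand the edge $a$ contributes $\lambda(\epsilon\times\epsilon)$, which we rewrite using \eqref{eq:diag}.

Take first the term containing $\Delta_M$. By the projection formula, it is obtained from the product of the classes $\kappa_r$ and $s^*\epsilon$ at the vertices of $\Gamma\setminus a$, by capping with $\Delta_M$ and contracting the other edges. These operations are maps of local systems on $B_S$. If $\Gamma\setminus a$ has a univalent internal vertex then the term vanishes, as $\kappa_1=0$. A bivalent internal vertex has weight zero, and contributes the class $\omega$, which comes from $B_S$. So this term depends only on the component of $\mu(x)$ of weight $w-2$, and it vanishes.

If $a$ is not a loop, the term containing $\Delta_E$ identifies the two ends of $a$, and gives $\gamma\mu(x)_{\Gamma/a,c}$.

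If $a$ is a loop, we instead restrict \eqref{eq:diag} to the diagonal. The right-hand side becomes the difference $e(T_vE)-f^*e(TM)$ of Euler classes, times the class of the constant loop. The $\theta$-structure identifies the two bundles outside a trivial disc bundle around $s$. So the difference is $(\chi(M_S)-\chi(M))\,s_!(1)$. The sum is therefore $\sum_ig_i$ times a polynomial in the $g_i$.

Setting all $g_i=0$ shows that the weight $w$ component of $x$ is a cycle for \eqref{eq:d}. So the associated graded is contained in $K(I)$.

Conversely, let $y\in K(I)$ be non-zero of weight $w$, and pick $i\in I$. By Lemma \ref{lem:gamma} there is an $x\in H_*(\cX(I))$ with the same restriction to $C^0(I\setminus i)$ as $y$. The non-zero component of $x$ of lowest weight lies in $K(I)$, on which restriction is injective by Lemma \ref{lem:koszul}. So that component is $y$.
\end{proof}

\section{The proofs of Theorem \ref{thm:A} and Corollary \ref{cor:B}}\label{sec:proofA}

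\subsection{Polynomiality}
Fix $q$, and write $H(S)=H_q(X_1(S))$.

\begin{lemma}\label{lem:FI}\
\begin{enumerate}[(i)]
\item If $S'$ is infinite and disjoint from $S$, then a copy of $\tau$ supported in $S'$ has a lift to $\pi_1A_2(S')$ which fixes the image of $H(S)\to H(S\cup S')$.
\item There is an $r$ such that, for disjoint infinite sets $S'$ and $S_i$ with $i\in I_0$ and $|I_0|>r$, the cube of chain complexes $I\mapsto H(S'\cup S_I)$ is cartesian.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A^{\mathrm{fr}}(S')$ be the fibre of the plus-construction on the framed moduli space of $W_{S'}$. Gluing gives a family of maps from the arrow $\cM(S)\to B\bU(S)$ to the arrow $\cM^+\to B\bU^+$, parametrised by $A^{\mathrm{fr}}(S')$. The parameter space is acyclic and the targets are infinite loop spaces, so this family is canonically constant. We obtain a map $X_1(S)\times A^{\mathrm{fr}}(S')\to A_1(S\cup S')$ over $A^{\mathrm{fr}}(S')\to A_2(S\cup S')$, which gives (i).

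Moving the summands defines a homomorphism from the universal central extension of the finitary alternating group to $\pi_1A^{\mathrm{fr}}(\bN)$. A lift of a permutation $\sigma$ identifies the squares defining $X_1(S)$ and $X_1(\sigma S)$. For finite $S$, the constancy just proved shows that the resulting map $H(S)\to H(\sigma S)$ depends only on $\sigma|_S$. So $H$ extends to a functor on finite sets and injections, that is, to an $\mathsf{FI}$-module.

For any $\mathsf{FI}$-module and infinite $S'$, the map $H(S')\to H(S'\cup S_i)$ is injective, because the finitely many new elements needed to kill a class can be moved into $S'$. The cokernel is again an $\mathsf{FI}$-module in the variable $S'$. By induction, the total cofibre of the cube in (ii) is the vector space
\[H(S'\cup S_{I_0})\Big/\sum_{i\in I_0}H(S'\cup S_{I_0\setminus i}).\]

By Corollary \ref{cor:nil} there is an $r$ such that any product of $r+1$ factors $\tau_i-1$ vanishes on $H(\bN)$. This does not depend on the choice of disjoint supports, as any two finite choices are conjugate. Let $y\in H(S'\cup S_{I_0})$, and fix a finite support for it. Choose disjoint infinite sets $T_i\subset S'$ missing the support, and even permutations $\sigma_i$ of $S_i\cup T_i$ which move the part of the support in $S_i$ into $T_i$. In the quotient above, $\prod_i(\sigma_i-1)y$ equals $\pm y$. The groups $\pi_1A_2(S_i\cup T_i)$ commute with each other, and each is normally generated by a copy $\tau_i$ of $\tau$. So $\prod_i(\sigma_i-1)$ lies in the ideal of the group ring generated by $\prod_i(\tau_i-1)$. It acts by zero if $|I_0|>r$.
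\end{proof}

\begin{lemma}\label{lem:orbits}
With the same $r$, the cube $I\mapsto C_*\big(\prod_{i\in I}A_2(S_i);H(S'\cup S_I)\big)$ is cartesian if $|I_0|>r$.
\end{lemma}

\begin{proof}
For $I_1\subset I_0$, let $D(I_0,I_1;S')$ be the total cofibre of the cube in which the product is taken only over $i\in I\cap I_1$. We show by induction on $|I_1|$ that it vanishes. The case $I_1=\varnothing$ is Lemma \ref{lem:FI} (ii).

Let $i\in I_1$, and write $Z(-)=D(I_0\setminus i,I_1\setminus i;-)$. The cofibre of $Z(S')\to Z(S'\cup S_i)$ is $D(I_0,I_1\setminus i;S')$, so this map is an equivalence by induction. By Lemma \ref{lem:FI} (i), a lift of $\tau$ then acts trivially on the homology of $Z(S'\cup S_i)$. Hence all of $\pi_1A_2(S_i)$ does. As $A_2(S_i)$ is acyclic, the map $Z(S'\cup S_i)\to C_*(A_2(S_i);Z(S'\cup S_i))$ is an equivalence too. The cofibre of the composite is $D(I_0,I_1;S')$.
\end{proof}

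\subsection{The proofs}
If $X$ is a connected based space with $H_1(X)=0$, its localisation with respect to rational homology is simply-connected. Let $\ell(X)$ be the underlying chain complex of its Quillen model \cite{Quillen}, graded so that $H_k(\ell(X))$ is the $k$th homotopy group of the localisation. It has a natural complete filtration by bracket length. The quotients are $\mathrm{Lie}^p(\widetilde C_*(X)[-1])[1]$, and the first differential is that of $\cL H_*(X)$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
It remains to prove (ii). Let $I$ and $J$ range over the finite subsets of two disjoint infinite sets of indices. If $(I,J)\neq(\varnothing,\varnothing)$ then $\cX(I,J)$ fibres over an acyclic space with fibre $X_1(\bN_{I\cup J})$. So it is connected and has $H_1=0$, by Proposition \ref{prop:simply}. The same proposition gives $H_k(\ell X_1(\bN_J))=\pi_k(X_1(\bN_J))\oq$ for $k\geq2$ and $J\neq\varnothing$. Finite limits commute with rationalisation in these degrees, so Proposition \ref{prop:descent} gives
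\[\pi_k(F(M))\oq\cong H_k\big(\lim_{J\neq\varnothing}\ell\cX(\varnothing,J)\big)\qquad(k\geq2).\]

Fix $J\neq\varnothing$. We have $C_*(\cX(I,J))=C_*\big(\prod_{i\in I}A_2(\bN_i);C_*(X_1(\bN_{I\cup J}))\big)$. If the coefficients are replaced by a Postnikov truncation, this becomes a polynomial functor of $I$ by Lemma \ref{lem:orbits}. So every tensor power of $\widetilde C_*(\cX(-,J))$ is a limit of polynomial functors, and satisfies \eqref{eq:desc}. Hence so do the filtration quotients of $\ell\cX(-,J)$, and so does $\ell\cX(-,J)$ itself. For fixed $I\neq\varnothing$ the same holds for $\ell\cX(I,-)$, using Lemma \ref{lem:FI} (ii). Therefore
\[\lim_{J\neq\varnothing}\ell\cX(\varnothing,J)\simeq\lim_{I\neq\varnothing,\ J\neq\varnothing}\ell\cX(I,J)\simeq\lim_{I\neq\varnothing}\ell\cX(I).\]

Filter the last complex by $(|I|-1)+(p-1)$, where $p$ is the bracket length. This filtration is complete. The second page of its spectral sequence is the homology of $\lim_{I\neq\varnothing}\cL H_*(\cX(I))$, formed in each internal degree $t$. We call this page $\mathbf E_*(M)$. The weight filtration on the complex computing it is finite in each internal degree. By Proposition \ref{prop:split} and Corollary \ref{cor:limK}, it gives a spectral sequence from $H_*(\GC(M))$ to $\mathbf E_*(M)$.

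A class in filtration $e$ has degree $t-e$, so the filtration degree of a graph is its number of edges. Only finitely many graphs contribute to each degree, so the spectral sequence starting from $\mathbf E_*(M)$ converges strongly. Its differentials raise $e$ by at least two. The differentials of the weight spectral sequence preserve $t$, so they raise $e$ by one, and they raise the weight $2(e-v)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
A graph with $e-v=m$ has $m+1\leq e\leq3m$. So those with $m\geq2$ lie in degrees $\geq4n-6$. For $m=1$ there are three graphs: the figure eight, the dumbbell and $\Theta$. Collapsing the bridge identifies the automorphism group of the dumbbell with that of the figure eight, so the component of $d$ between their summands is an isomorphism. The homology of this part is thus $\Theta_*(M)$.

In particular no homology class has fewer than three edges, so $\Theta_*(M)$ receives no differentials. A differential leaving it lands on graphs with at least four edges, so in degree $\geq4n-6$.
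\end{proof}

\section{The proofs of Theorems \ref{thm:C} and \ref{thm:D}}\label{sec:asph}

\subsection{Preparation}
Let $M$ be aspherical, possibly with boundary, and let $\pi$ satisfy the rational Farrell--Jones conjectures. Let $\cG=\Omega\Map_\partial(M,B\STop(2n))$, based at $TM$, and let $\cS^{\mathrm{Top}}=\hAut_\partial(M)/\Homeo_\partial(M)$. Smoothing theory \cite[Essay V]{KS} gives an exact sequence
\begin{equation}\label{eq:smooth}
\cdots\lra\pi_k(\cG)\lra\pi_k(\cS(M))\lra\pi_k(\cS^{\mathrm{Top}})\lra\pi_{k-1}(\cG)\lra\cdots.
\end{equation}
The components of $\hAut_\partial(M)$ are aspherical, so $\pi_k(\cS^{\mathrm{Top}})=\pi_k(B\Homeo_\partial(M))$ for $k\geq3$. For $k\geq2$ we have maps
\[b\colon\pi_k(\cG)\oq\lra\GW_{k+1}(M),\qquad c\colon\pi_k(\cG)\oq\lra\Pi_k,\]
where $\Pi_k=\pi_{k+1}\Map_\partial(M,B\STop\times K(\bZ,2n))\oq$, and $c$ records the Hirzebruch $L$-classes and the Euler class.

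\begin{lemma}\label{lem:detect}
We have $\dim\GW_{k+1}(M)=\dim\Pi_k<\infty$ and $\ker(b)\subset\ker(c)$. So if $c$ is surjective, then $b$ is surjective and has the same kernel.
\end{lemma}

\begin{proof}
Rationally, hermitian $K$-theory is the sum of $L$-theory and the part of $K$-theory fixed by duality \cite{CDH,HS}. By Borel's calculation, duality acts by $-1$ on $K_i(\bZ)\oq$ for $i>0$; see \cite{FH78}. The Farrell--Jones conjectures therefore give
\[\GW_{k+1}(M)\cong H_{k+1}(M)\oplus\bigoplus_{i\geq1}H_{2n+k+1-4i}(M).\]
By Poincar\'e duality this is isomorphic to $\Pi_k$.

Let $x\in\pi_k(\cG)$ have $b(x)=0$, and let $\xi$ be the Euclidean bundle over $S^{k+1}\times M$ which it defines. After replacing $x$ by a multiple, its image in $\cS(M)$ lifts to $F(M)$. This gives a map $S^k\to A_1$ with a nullhomotopy in $A_2$. As $A_1$ is acyclic, the map extends over a stably framed manifold $B_0$ with boundary $S^k$.

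The bundle over $S^k$ is topologically trivialised. So we obtain a topological $M_S$-bundle $E$ over the closed manifold $B=B_0\cup D^{k+1}$, with a degree one normal map $E\to B\times M$. Away from the section $s$, this map identifies $T_vE$ with the pullback of $\xi$. The kernel is classified by a map $B\to B\bU$ which factors through the acyclic space $A_2$. That map is therefore stably framed bordant to a constant map.

The rational surgery obstruction of $E\to B\times M$ is the class of the Poincar\'e complex $C_*(B;P[n])$ over $\bQ\pi$. This is a bordism invariant of the map $B\to B\bU$, and it vanishes for a constant hyperbolic form. So it is zero. It is also the image under assembly of the homology class in $M$ dual to $(L(\xi)-L(TM))/[B]$; see \cite{Ranicki}. Assembly is rationally injective, so the $L$-class components of $c(x)$ vanish.

For the Euler class, restrict \eqref{eq:diag} to the diagonal and push forward to $B\times M$. This expresses $e(\xi)-e(TM)$ as the sum of a class pulled back from $M$ and the contraction $\lambda(\omega)$. The latter is pulled back from $B\bU\times M$. Both have zero slant product with $[B]$, so $c(x)=0$.
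\end{proof}

Take $M=D^{2n}$, where $\cS^{\mathrm{Top}}$ is contractible by the Alexander trick. Krannich and Kupers \cite[Theorem 6.8]{KK} proved that $B\STop(d)\to B\STop$ is surjective on rational homotopy groups for $d\geq6$. So $c$ is surjective. Lemma \ref{lem:detect} and Theorem \ref{thm:A} (i) then give short exact sequences
\begin{equation}\label{eq:top}
0\to\pi_{i-2n-1}(F(D^{2n}))\oq\to\pi_i(B\STop(2n))\oq\to\pi_i(B\STop\times K(\bZ,2n))\oq\to0
\end{equation}
for $i\geq2n+3$. For smaller $i$ the right-hand map is an isomorphism, by \cite[Corollary D]{KRW}.

\subsection{The proofs}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We have $\Theta_*(D^{2n})=0$, because of the sign representation. By Corollary \ref{cor:B} and \eqref{eq:top}, the fibre of $B\STop(2n)\to B\STop\times K(\bZ,2n)$ is rationally $(6n-6)$-connected. As $M$ has dimension $2n$, the map $c$ is bijective for $k\leq4n-7$ and surjective for $k=4n-6$. By Lemma \ref{lem:detect} the same holds for $b$. Theorem \ref{thm:A} (i) now shows that
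\[\pi_k(\cG)\oq\oplus\pi_k(F(M))\oq\lra\pi_k(\cS(M))\oq\]
is an isomorphism for $2\leq k\leq4n-7$. The result follows from \eqref{eq:smooth} and Corollary \ref{cor:B}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
First, the connecting maps in \eqref{eq:smooth} vanish, by an argument going back to \cite{FH81}. A homeomorphism homotopic to the identity lifts to a bounded homeomorphism of hyperbolic space, which extends by the identity to the sphere at infinity. So for a fibre homotopy trivialised $M$-bundle, the vertical tangent microbundle is the interior of a disc bundle whose boundary is pulled back from $M$. By the Alexander trick the disc bundle is pulled back from $M$ too.

It therefore suffices to show that $\dim\pi_k(\cS(M))\oq\leq\dim\pi_k(\cG)\oq$, with the left-hand side finite, for $k\geq3$ outside the bands.

The centraliser of a non-trivial subgroup of $\pi$ is trivial or infinite cyclic. So the components of $\Map(\Gamma,M)$ have homology in degrees $\leq1$, except for the component of the constant maps, which is equivalent to $M$. For graphs with $e-v=m$, the former contribute only to the $m$th band $[(2n-3)m,(2n-1)m]$. The constant maps contribute $H_*(M)\otimes\GC(D^{2n})$, and the part of $\GC(D^{2n})$ with $e-v=m$ lies in degrees $[(2n-3)m,(2n-1)m-1]$. Its product with $H_0(M)$ lies in the $m$th band, and its product with $H_{2n}(M)$ lies in the next. So Theorem \ref{thm:A} and Lemma \ref{lem:detect} give
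\begin{equation}\label{eq:bound}
\dim\pi_k(\cS(M))\oq\leq\dim\Pi_k+\sum_{0<i<2n}\dim H_i(M)\cdot\dim H_{k-i}(\GC(D^{2n})).
\end{equation}

We now bound $\pi_k(\cG)\oq$ from below. Since $k$ lies in a gap, the bands below $k$ are separated by gaps. For the disc, a differential in Theorem \ref{thm:A} cannot preserve $m$, as the degree is then determined by the number of edges. So $\pi_j(F(D^{2n}))\oq=H_j(\GC(D^{2n}))$ for $2\leq j\leq k$.

The rational Pontrjagin classes of $M$ vanish, so its tangent bundle is rationally pulled back along the collapse $M\to S^{2n}$. Consider the Federer spectral sequence from $H^p(M)\otimes\pi_q(B\STop(2n))$ to $\pi_{q-p-1}(\cG)\oq$. Its differentials are given by Whitehead products with a class in $H^{2n}(M)\otimes\pi_{2n}(B\STop(2n))$, so they can only go from $p=0$ to $p=2n$. By \eqref{eq:top}, the terms with $0<p<2n$ account for the sum in \eqref{eq:bound} and for the corresponding part of $\Pi_k$.

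The differentials vanish for the $H$-space $B\STop\times K(\bZ,2n)$. So the part of $\Pi_k$ with $p=2n$ is not hit. The part with $p=0$ could only map to $\pi_{k-1}(F(D^{2n}))\oq$, which is zero because $k$ lies outside the bands. So $\dim\pi_k(\cG)\oq$ is at least the right-hand side of \eqref{eq:bound}.
\end{proof}

\end{document}
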